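\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{On the Isomorphism Conjecture in Banach algebra $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cala}{{\mathcal A}}
\newcommand{\cald}{{\mathcal D}}
\newcommand{\calf}{{\mathcal F}}
\newcommand{\call}{{\mathcal L}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\IK}{{\mathbb K}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\Kt}{K^{\rm top}}
\newcommand{\e}{\epsilon}
\newcommand{\dd}{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\colim}{colim}
\renewcommand{\labelenumi}{(\roman{enumi})}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
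\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Isomorphism Conjecture for unconditional completions}

An Isomorphism Conjecture predicts that the $K$-theory of a convolution algebra
can be assembled from homological data. For group rings this is the conjecture of
Farrell and Jones. Bartels, Farrell, Jones and Reich \cite{BFJR} proved it in low
degrees for fundamental groups of closed negatively curved manifolds, by
combining a transfer with the geodesic flow. Here we construct a transfer and a
flow for completed convolution algebras, and they need no geometric hypothesis.

We work with groupoids, so that locally compact groups, foliations and coarse
spaces are treated together. A \emph{groupoid} $G$ will always be second
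countable, locally compact and Hausdorff, with a Haar system. A
\emph{$G$-algebra} is a separable $G$-$C^*$-algebra in the sense of \cite{LeGall}.
For a $G$-algebra $B$ put
\[
\Kt_*(G,B)=\colim_Z KK_G^*(C_0(Z),B),
\]
where $Z$ runs through the $G$-compact subsets of the universal proper $G$-space.
The Baum--Connes Conjecture \cite{BCH,Tu1} identifies these groups with the
$K$-theory of the reduced crossed product. It is false for groupoids and for
groups with coefficients \cite{HLS}. According to the recent preprints
\cite{OA1,OA2}, surjectivity and injectivity both fail even for discrete groups
and $B=\IC$. Bost proposed to replace the $C^*$-norm by the $L^1$-norm, and
Lafforgue \cite{La02,La07} isolated the relevant property of this norm.

\begin{definition}
An \emph{unconditional completion} $\cala(G)$ is the completion of the
convolution algebra $C_c(G)$ in an algebra norm for which $|f_1|\le |f_2|$
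implies $\|f_1\|_\cala\le\|f_2\|_\cala$. For a $G$-algebra $B$, the Banach
algebra $\cala(G,B)$ is the completion of the algebra of compactly supported
continuous sections of $r^*B$ in the norm
\begin{equation}\label{norm}
\|x\|=\inf\{\|f\|_\cala \mid f\in C_c(G),\ f(g)\ge \|x(g)\| \text{ for all } g\}.
\end{equation}
\end{definition}

The basic example is $L^1(G)$. Its norm is the supremum of the $L^1$-norms over
all range and source fibers. Another example is given by the norm
$\|\,|f|\,\|_{C^*_r(G)}$. Lafforgue constructs an assembly map for every
unconditional completion. If $\cala(G)$ maps to $C^*_r(G)$, the Baum--Connes map
factors over it.

\begin{conjecture}[Bost Conjecture]\label{conj}
The assembly map
\[
\mu\colon \Kt_*(G,B)\to K_*(\cala(G,B))
\]
is an isomorphism.
\end{conjecture}

See \cite[Conjecture 11]{GJV} for locally compact groups and \cite[5.1]{Pa1} for
groupoids. Lafforgue \cite{La02} proved the conjecture for a class of groups
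which contains the a-T-menable groups, the closed subgroups of reductive groups
over local fields and, by \cite{MY}, the hyperbolic groups. In \cite{La07} he
treats negatively curved foliations. The $L^1$-version holds for colimits of
hyperbolic groups \cite{BEL}, and inheritance properties for open subgroups and
actions on trees are studied in \cite{Pa2}. These results all start from an action
on a space with some form of nonpositive curvature. One consequence of the
conjecture for discrete groups, the $\ell^1$-Bass Conjecture \cite{BCM}, has
recently been proved in general \cite{OA3}.

\subsection{Main Results and Corollaries}

We prove Conjecture~\ref{conj} in full.

\begin{theorem}\label{main}
Let $G$ be a second countable locally compact Hausdorff groupoid with a Haar
system. For every unconditional completion $\cala(G)$ and every $G$-algebra $B$
the assembly map
\[
\mu\colon \Kt_*(G,B)\to K_*(\cala(G,B))
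\]
is an isomorphism.
\end{theorem}

Surjectivity is Theorem~\ref{surj} and injectivity is Theorem~\ref{inj}. Both
sides commute with the directed union of the separable invariant subalgebras of
$B$, so separability of $B$ can be dropped afterwards. Two special cases are the
following.

\begin{corollary}
For every second countable locally compact group $G$ and every $G$-algebra $B$ we
have $\Kt_*(G,B)\cong K_*(L^1(G,B))$. The same holds if $G$ is the holonomy or
monodromy groupoid of a foliation, provided it is Hausdorff.
\end{corollary}

Next let $N$ be a uniformly discrete metric space of bounded geometry. Consider
the matrices $(T_{xy})_{x,y\in N}$ of finite propagation whose entries are
uniformly bounded compact operators on $\ell^2$. Their completion in the operator
norm is the Roe algebra, for which the coarse Baum--Connes Conjecture fails
\cite{HLS}. Let ${\mathcal S}(N)$ be their completion in the norm
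\[
\max\Big\{\sup_x\sum_y\|T_{xy}\|,\ \sup_y\sum_x\|T_{xy}\|\Big\}.
\]

\begin{corollary}
For every such $N$ the coarse $K$-homology $KX_*(N)$ is isomorphic to
$K_*({\mathcal S}(N))$.
\end{corollary}

\begin{proof}
By \cite[Sections 3 and 4]{STY} the coarse groupoid of $N$ has the form
$G\ltimes\beta N$ with $G$ second countable and \'etale. Moreover
$KX_*(N)=\Kt_*(G\ltimes X',B)$ for $B=\ell^\infty(N,{\mathcal K}(\ell^2))$ and
every metrizable equivariant quotient $X'$ of $\beta N$ over the unit space of
$G$. The algebras $L^1(G\ltimes X',B)$ are completions of the algebra of matrices
above. The norm of a given matrix decreases with $X'$. It equals the norm in
${\mathcal S}(N)$ once the norms of the entries define a function on
$G\ltimes X'$. So ${\mathcal S}(N)$ is the colimit of these Banach algebras. Now
use Theorem~\ref{main} and the continuity of $K$-theory.
\end{proof}

There are also consequences for $C^*$-algebras. For $f\in C_c(G)$ let $\|f\|_2$
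be the supremum of its $L^2$-norms over all range and source fibers. We say that
$G$ has \emph{subexponential decay} if for every compact $T\subset G$ we have
$\|f\|_{C^*_r(G)}\le e^{o(n)}\|f\|_2$, uniformly for $f$ supported in $T^n$.
Locally compact groups and groupoids with the rapid decay property are examples.
Among them are the mapping class groups \cite{BM}.

\begin{corollary}
If $G$ has subexponential decay, then the Baum--Connes map
$\Kt_*(G)\to K_*(C^*_r(G))$ is an isomorphism.
\end{corollary}

\begin{proof}
Use the completion with $\|f\|_\cala=\|\,|f|\,\|_{C_r^*(G)}$. Let $y$ be a matrix
over $C_c(G)$. The entries of $y^n$ have $\|\cdot\|_2$-norm at most
$C\|y\|_{C^*_r}^{n-1}$. So the spectral radius of $y$ over $\cala(G)$ is at most
$\|y\|_{C^*_r}$. Approximate idempotents, pairs of mutually inverse matrices, and
paths of these over $C^*_r(G)^+$ by matrices $q$, respectively $u,v$, over
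$C_c(G)^+$. Applying the estimate to $q^2-q$, $1-uv$ and $1-vu$ shows that
$\cala(G)\to C_r^*(G)$ is an isomorphism in $K$-theory.
\end{proof}

\subsection{A brief outline}

After the preparations in Section~\ref{prep} the proof has three parts.

{\bf First part.} In Section~\ref{geom} we consider step functions from $[0,1]$
to a fiber of $G$. Those with values $\sigma=(g_0,\dots,g_n)$ form a simplex,
whose \emph{mass} $M(\sigma)$ is roughly the length of the path $\sigma$. We map
the step functions equivariantly to the unit sphere of the regular representation.
On simplices of mass at most $R$ this map $\psi$ has two properties. Its
derivative has Hilbert--Schmidt norm $O(\sqrt R)$. Its image is covered by
$e^{CR}$ small balls, where $C$ does not depend on their radius. In
Section~\ref{squeeze} we deduce that every Lipschitz function of $\psi$, with
values in any Banach space, is close to a function whose derivative is a small
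multiple of the mass, up to an additive constant. This replaces the control which
negative curvature provides in \cite{BFJR}.

{\bf Second part.} Shifting a step function to the right contracts the space of
step functions. In Section~\ref{complex} we build a Banach chain complex on which
this flow gives a contraction modulo finite rank, of universally bounded norm. For
non-discrete $G$ the vertices move in a continuum, and no truncation of the
complex has finite rank. We deal with this by measuring each vertex in a dual
Lipschitz norm which weakens along the flow. In Section~\ref{transfer} the complex
is used to transfer idempotents. The outcome is that an equivariant Lipschitz
family of homomorphisms, parametrized by the regular representation and zero on
its unit sphere, is zero in $K$-theory at the origin.

{\bf Third part.} In Section~\ref{bott} we obtain such a family from the Bott map
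of a Hilbert space, taken modulo a proper ideal. Surjectivity follows in
Section~\ref{secsurj}. In Section~\ref{secinj} we derive injectivity from
surjectivity for all coefficients.

Several ideas are borrowed. The combination of transfer and flow goes back to
\cite{FJ}, compare \cite{BFJR,BL}. Banach complexes with exponential weights are
used by Lafforgue \cite{La02}. The map $\psi$ is a variant of the embeddings into
the $L^2$-sphere in \cite{BCG}. The idea that high dimensional simplices spanned by
paths are scarce enough to be compressed is related to the approach to the Bass
Conjectures in \cite{OA3}, although no result from there is used.
Lemma~\ref{count} uses Maurey's sampling argument \cite{Pisier}, and
Lemma~\ref{gauss} adapts localized bounds for exponential weights from statistics
\cite{Catoni}. The compactness argument in Proposition~\ref{parametrix} is modelled
on that for transfer operators \cite{IM}. Section~\ref{bott} is a version of the
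construction of Higson, Kasparov and Trout \cite{HKT,HK}, which Tu \cite{Tu2}
extended to groupoids.

\subsection{Some conventions and notations}

We write $X$ for the unit space of $G$, $r$ and $s$ for range and source, and
$\lambda^u$ for the Haar measure on $G^u=r^{-1}(u)$. The fiber of a $G$-algebra
$B$ at $u$ is $B_u$. Tensor products of $C^*$-algebras are maximal, and
$\otimes_X$ is the tensor product over $C_0(X)$. The letter $C$ denotes constants
which may change from line to line. A constant is \emph{universal} if it depends on
nothing at all. Expectations are denoted by $\IE$.

\section{Preparations}\label{prep}

\subsection{Formal properties of the assembly map}\label{formal}

Fix $G$ and $\cala(G)$, and put $F_*(B)=K_*(\cala(G,B))$. We use the following
known facts.
\begin{enumerate}
\item $F_*$ and $\Kt_*(G,-)$ are functors on the Kasparov category $KK_G$, and
$\mu$ is a natural transformation compatible with suspension
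\cite[Section 1 and Appendix]{La07}.
\item $F_*$ turns extensions into six-term exact sequences and commutes with
closures of increasing unions of ideals. Indeed, a partition of unity shows that
$\cala(G,B/J)$ carries the quotient norm of $\cala(G,B)/\cala(G,J)$.
\item A surjection of $G$-algebras is a $KK_G$-equivalence if its kernel is
equivariantly contractible and it has an equivariant $C_0(X)$-linear completely
positive contractive section. This follows from the exact sequences for semisplit
extensions, see \cite{Tu1}.
\item Let $Y$ be a locally compact proper $G$-space and $B$ a
$G\ltimes Y$-algebra. Such algebras are called \emph{proper}. Then the composition
\[
\Kt_*(G\ltimes Y,B)\xrightarrow{\ \nu_Y\ }\Kt_*(G,B)\xrightarrow{\ \mu\ }F_*(B)
\]
is bijective, where $\nu_Y$ is the forgetful map. This combines the Baum--Connes
Conjecture for proper groupoids \cite{Tu1,Tu2} with the fact that, for proper $B$,
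all unconditional completions have the same $K$-theory as the crossed product
\cite{La02,La07}. Compare \cite{Pa1}.
\end{enumerate}

By the stabilization theorem \cite{Kasparov} the field of real Hilbert spaces
$L^2(G^u)\oplus\ell^2$ over $X$ is trivial. We identify it with $X\times H$. So
every $L^2(G^u)$ is a subspace of one real Hilbert space $H$. Left translation,
extended by the identity on $\ell^2$, becomes a strongly continuous homomorphism
$o\colon G\to O(H)$.

\subsection{An index for almost idempotents}\label{index}

Let $R$ be a unital Banach algebra. A bounded map of Banach right $R$-modules has
\emph{finite rank} if it factors over some $R^m$. It is \emph{Fredholm} if it is
invertible modulo maps of finite rank. If $f\colon E\to E'$ is Fredholm, there is
$w\colon R^m\to E'$ such that $(f,w)$ is split surjective. The kernel is then
finitely generated projective, and $[\ker(f,w)]-[R^m]\in K_0(R)$ is the index of
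$f$. As usual, Fredholm maps form an open set on which the index is locally
constant. The index of an odd endomorphism of a $\IZ/2$-graded module is the index
of its restriction to the even part.

Now let $E$ be a $\IZ/2$-graded Banach $R$-module with an odd differential $\dd$.
Assume that its norm is $|\xi|+|\dd\xi|$ for some seminorm $|\cdot|$. For a
homogeneous endomorphism $T$ let $\delta T$ be the graded commutator $[\dd,T]$, and
let $|T|$ be the operator seminorm with respect to $|\cdot|$. The endomorphisms
with $|T|+|\delta T|<\infty$ span a Banach algebra $\call$. From
$|\delta(T^n)|\le n|T|^{n-1}|\delta T|$ we see that a power series in $T\in\call$
converges in $\call$ as soon as $|T|$ is less than its radius of convergence. In
particular an even $q\in\call$ with $|q^2-q|<1/4$ determines the idempotent
\[
\hat q=\tfrac12+(q-\tfrac12)\big(1+4(q^2-q)\big)^{-1/2}.
\]
We use the same notation in $R$.

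\begin{proposition}\label{indexprop}
For every $D\ge1$ there is $\e_D>0$ with the following property. Suppose that
$h\in\call$ is odd, $k\in\call$ is even and of finite rank, $|h|\le D$ and
$|\delta h-1+k|\le\e_D$. Call an even $q\in\call$ \emph{admissible} if
\[
|q|\le D,\qquad |q^2-q|\le 1/8,\qquad |\delta q|\le\e_D .
\]
Then admissible elements have an index $\ind(q)\in K_0(R)$ such that:
\begin{enumerate}
\item The index is constant along continuous paths of admissible elements.
\item Let $\aug\colon E\to R$ and $i\colon R\to E$ be even chain maps with
$\aug\circ i=1$. Let $h_1$ be a bounded odd endomorphism with $\aug\circ h_1=0$ and
$\delta h_1=1-i\circ\aug$. If $\delta q=0$ and $\aug\circ q=\bar q\cdot\aug$ for
some $\bar q\in R$ with $\|\bar q^2-\bar q\|<1/4$, then $\ind(q)=[\hat{\bar q}]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\e=\e_D$, $p=\hat q$ and $f=\e^{-1/2}\dd+\e^{1/2}h$. With constants
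depending only on $D$ we have $|p|\le C$ and $|\delta p|\le C\e$. Hence
$[f,p]\in\call$ and $|[f,p]|\le C\e^{1/2}$. Now
\[
(pfp)^2=pf^2p+p[f,p]^2p=p+T-pkp,
\]
where $T=p(\delta h-1+k+\e h^2+[f,p]^2)p\in\call$ and $|T|\le C\e$. For small $\e$
the operator $p+T$ is invertible on $pE$. So $pfp$ is Fredholm on $pE$, and we let
$\ind(q)$ be its index. A continuous path of idempotents is conjugate to a constant
path, which gives (i).

In (ii) the idempotent $p$ is a chain map, and $p\circ i$ splits
$\aug\colon pE\to\hat{\bar q}R$. Thus $pE=E'\oplus\hat{\bar q}R$, where the kernel
$E'$ is contracted by $ph_1$. Let $c_1$ be this contraction extended by zero, let
$c_0=php$, and let $c_u=(1-u)c_0+uc_1$. Every $\delta c_u$ is Fredholm on $pE$, and
$(\dd+tc_u)^2=t(\delta c_u+tc_u^2)$. So $\dd+tc_u$ is Fredholm for $u=0$ and
$0<t\le\e$, by the estimate above. It is also Fredholm for all $u\in[0,1]$ if $t>0$
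is small enough. For small $t$ the operator $\dd+tc_1$ is invertible on $E'$ and
zero on $\hat{\bar q}R$.
\end{proof}

\section{Geometric preparations}\label{geom}

In this and the next two sections we fix a compact set $X_0\subset X$ and a compact
subset $T$ of $G_0=r^{-1}(X_0)\cap s^{-1}(X_0)$. Choose a relatively compact open
neighborhood $U$ of $X_0$ and put
\[
V=r^{-1}(X_0)\cap s^{-1}(U),\qquad V^u=V\cap G^u .
\]
The groupoid $G_0$ acts on $V$ from the left. Choose $c\ge0$ in $C_c(V)$ with
$\int c\,d\lambda^u=1$ for all $u\in X_0$. Choose $\vartheta\ge 0$ in $C_c(U)$ with
$\vartheta=1$ on $X_0$, and let $dv$ be the invariant measure
$\vartheta(s(v))\,d\lambda^u(v)$ on $V^u$. Multiplication by $\sqrt{\vartheta\circ s}$
embeds $L^2(V^u,dv)$ in $L^2(G^u)$. If $G$ is a group, then simply $V=G$ and $dv$ is
Haar measure.

\subsection{A metric of exponential growth}

\begin{lemma}\label{metric}
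There are $G_0$-invariant functions $d,\phi\colon V\times_{X_0}V\to[0,\infty)$,
where $\phi$ is continuous and $d$ is lower semicontinuous and a metric on each
$V^u$, with the following properties. We write $|g|=d(r(g),g)$.
\begin{enumerate}
\item The function $|\cdot|$ is locally bounded, has compact sublevel sets, and is
at most $1$ on $T\cup\supp c$.
\item Each $\phi(v,-)$ is $1$-Lipschitz. For some $\kappa>0$ the integrals
$\int e^{-\kappa\phi(v,u)}dv$ converge uniformly in $u\in X_0$.
\item Every ball of radius $R$ in every $V^u$ is covered by $C(\eta)e^{CR}$ balls of
radius $\eta$.
\item Every point of $V$ has neighborhoods which meet all fibers in sets of
uniformly small diameter. The functions in $C_c(V)$ which are uniformly Lipschitz
on the fibers are dense in $C_0(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be a closed symmetric neighborhood of $X$ in $G$ whose product with any
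compact set is compact. A compact set $Z$ is covered by a finite number $n(Z)$ of
open sets $O$ with $O^{-1}O\subset N$. So each range fiber of $Z$ lies in $n(Z)$
sets of the form $gN$. Choose a continuous proper symmetric function
$\ell_0\colon G\to[1,\infty)$ which grows so fast that
$n(N\cdot\{\ell_0\le k\})\le Ck$ for all $k\ge1$. Put
\[
\ell(g)=\min\{\ell_0(g_1)+\dots+\ell_0(g_n)\mid n\ge1,\ g=g_1\cdots g_n\}.
\]
This function is symmetric and subadditive and has compact sublevel sets. It is
also upper semicontinuous because multiplication is open. Hence it is continuous.
For $\ell(g)\le R$ there are at most $4^R$ possible sequences
$k_i=\lceil\ell_0(g_i)\rceil$. By induction on $n$, the products with a given range
and a given sequence lie in $\prod (Ck_i)$ sets $gN$. So every range fiber of
$\{\ell\le R\}$ is covered by $e^{CR}$ sets $gN$.

Choose $c'\ge0$ in $C_c(G)$ with $\int c'\,d\lambda^u=1$ for $u\in\overline U$. For
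$g\in V^u$ and $v\in G^u$ put
\[
\phi(v,g)=\int\ell(v^{-1}gb)\,c'(b)\,d\lambda^{s(g)}(b).
\]
This differs from $\ell(v^{-1}g)$ by a bounded amount. Let $a_1,a_2,\ldots\in C_c(G)$
be bounded by $1$ and span a dense subspace of $C_0(G)$. Let
$\beta\colon U\to[0,\infty)$ be continuous and proper. For $g,g'\in V^u$ define
\begin{align*}
d_0(g,g')&=\sup_{v\in G^u}|\phi(v,g)-\phi(v,g')|
+\sum_k2^{-k}\sup_{v\in G^u}|a_k(v^{-1}g)-a_k(v^{-1}g')|,\\
d(g,g')&=d_0(g,g')+|\beta(s(g))-\beta(s(g'))| .
\end{align*}
These are invariant metrics, lower semicontinuous because $r$ is open. The
difference $d_0(g,g')-\ell(g^{-1}g')$ is bounded. Moreover $d_0(g,g')$ tends to zero
uniformly as $b=g^{-1}g'$ approaches $\overline U$. Indeed the $a_k$ are uniformly
continuous, and the first supremum is at most a constant times the $L^1$-distance
between $c'$ and its translate by $b$. This gives (iv), since products of the $a_k$
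with Lipschitz bump functions of $\beta\circ s$ are Lipschitz.

Two points of $V\cap gN$ differ by an element of a fixed compact set. So
$V\cap gN$ has uniformly bounded measure and is uniformly totally bounded for
$d_0$. This gives (ii) and (iii), the term with $\beta$ costing only a factor
$O(1+R/\eta)$. Finally, multiply $d$ and $\phi$ by a small constant to get the last
assertion of (i).
\end{proof}

By (iv), compact subsets of $V$ admit cutoff functions and partitions of unity which
are uniformly Lipschitz on the fibers. We just call them Lipschitz.

\subsection{Step functions}

Let $\Delta^n=\{0\le\tau_1\le\dots\le\tau_n\le1\}$, and put $\tau_0=0$ and
$\tau_{n+1}=1$. A \emph{simplex} over $u\in X_0$ is a tuple
$\sigma=(g_0,\dots,g_n)$ in $V^u$. For $\tau\in\Delta^n$ let
$\gamma_{\sigma,\tau}\colon[0,1]\to V^u$ be the step function with value $g_i$ on
$(\tau_i,\tau_{i+1})$. The face $\tau_i=\tau_{i+1}$ corresponds to omitting $g_i$.

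\begin{definition}[Mass]
For a simplex $\sigma$ put
\[
m_0=1+|g_0|,\qquad m_i=1+d(g_{i-1},g_i),\qquad M=M(\sigma)=m_0+\dots+m_n .
\]
We equip the covectors $\xi=\sum\xi_i\,d\tau_i$ with the Euclidean norm
\[
|\xi|_\sigma^2=\sum_{i=1}^n(\xi_i/m_i)^2+\Big(\sum_{i=1}^n\xi_i\Big)^2 .
\]
The exterior powers $\Lambda^a$ get the induced Euclidean norms. For a Banach space
$A$ we give $\Lambda^a\otimes A$ the projective tensor norm, again denoted by
$|\cdot|_\sigma$. Two simplices of the same dimension over the same point are
\emph{neighbors} if $\dist(\sigma,\sigma')=\max_id(g_i,g_i')$ is at most $1$.
\end{definition}

The simplices of mass at most $R$ form a compact space. The numbers $m_i$ of
neighbors differ by at most $2$, and hence by a factor of at most $3$.

Fix a probability density $w$ on $\IR$ which is supported in $[0,1/2]$ and is the
square of a smooth function. For $\gamma=\gamma_{\sigma,\tau}$, $y\in[0,1/2]$ and
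$v\in V^u$ put
\begin{equation}\label{psi}
\begin{gathered}
\Phi_\gamma(y,v)=\kappa\int_0^1w(t-y)\,\phi(v,\gamma(t))\,dt,\qquad
p_y(v)=\frac{e^{-\Phi_\gamma(y,v)}}{\int e^{-\Phi_\gamma(y,v')}dv'},\\
\psi(\sigma,\tau)(v)=\Big(\int w(y)\,p_y(v)\,dy\Big)^{1/2}.
\end{gathered}
\end{equation}
Then $\psi(\sigma,\tau)$ is a unit vector in $L^2(G^u)\subset H$. It depends only on
$\gamma$ and is $G_0$-equivariant. By Lemma~\ref{metric}(ii), $\psi$ and all its
$\tau$-derivatives are continuous in $(\sigma,\tau)$. Write $\dd_i=\dd/\dd\tau_i$.
The Hilbert--Schmidt norm of $d\psi$ with respect to $|\cdot|_\sigma$ is given by
\[
|d\psi|_{HS}^2=\sum_i\|\dd_i\psi\|^2/m_i^2+\Big\|\sum_i\dd_i\psi\Big\|^2 .
\]

\begin{lemma}\label{HS}
We have $|d\psi|_{HS}\le C\sqrt M$ and $\|\dd_i\psi\|\le Cm_i$. If $\sigma'$ is a
neighbor of $\sigma$, then passing from $\sigma$ to $\sigma'$ changes $\psi$ and
each $\dd_i\psi$ by at most $CM\dist(\sigma,\sigma')$.
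\end{lemma}

\begin{proof}
With $W(t)=\int_t^\infty w$ we have
\[
\Phi_\gamma(y,v)=\kappa\phi(v,g_0)
+\kappa\sum_{i=1}^nW(\tau_i-y)\big(\phi(v,g_i)-\phi(v,g_{i-1})\big).
\]
So $|\dd_i\Phi_\gamma|\le Cm_i$. Since
$\dd_ip_y=p_y\cdot(\int\dd_i\Phi_\gamma\,p_y\,dv-\dd_i\Phi_\gamma)$, we get
$|\dd_i\psi|\le Cm_i\psi$ pointwise. The formula also shows
$\sum_i\dd_ip_y=-\dd p_y/\dd y$. Hence $\sum_i\dd_i(\psi^2)=\int w'(y)p_y\,dy$, and
Cauchy--Schwarz gives $4\|\sum_i\dd_i\psi\|^2\le\int w'^2/w<\infty$. As $n+1\le M$,
the first assertion follows.

Passing to $\sigma'$ changes $\Phi_\gamma$, $\dd_i\Phi_\gamma$, $\log p_y$ and
$\log\psi$ by at most $C\dist(\sigma,\sigma')$ at every point. Insert this into the
formula for $\dd_ip_y$ and into $2\psi\,\dd_i\psi=\int w(y)\,\dd_ip_y\,dy$ to get the
last assertion.
\end{proof}

\subsection{Counting}

\begin{lemma}\label{count}
There is a constant $C_1\ge1$ with the following property. For every $\eta>0$, every
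sufficiently large integer $R$ and every $u\in X_0$, there are at most $e^{C_1R}$
unit vectors such that each $\psi(\sigma,\tau)$, with $\sigma$ over $u$ and
$M(\sigma)\le R$, lies within $\eta$ of one of them.
\end{lemma}

It is essential that $C_1$ does not depend on $\eta$.

\begin{proof}
Choose a maximal $1$-separated subset of $V^u$. Move each vertex of $\sigma$ by at
most $1$ into this subset to get $\bar\sigma$. By Lemma~\ref{metric}(iii) there are
at most $e^{CR}$ possibilities for $\bar\sigma$. Put
$\bar\tau_i=\lfloor R\tau_i\rfloor/R$. For given $n<R$ there are at most $4^R$
possibilities for $\bar\tau$. Let $\bar\gamma=\gamma_{\bar\sigma,\bar\tau}$ and
$D(t)=1+d(\gamma(t),\bar\gamma(t))$. Then $\int_0^1D\le 3$.

Let $t$ be a random point of $[0,1]$ with density $D/\int D$. Then
$\Phi_\gamma-\Phi_{\bar\gamma}=\IE\,\Theta_t$, where
\[
\Theta_t(y,v)=\kappa\,w(t-y)\,a_t\,\big(\phi(v,\gamma(t))-\phi(v,\bar\gamma(t))\big),
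\qquad a_t=\frac{\int D}{D(t)}\le3 .
\]
Note that $|\Theta_t|\le C$. Let $0<\eta'<1$. For fixed $\bar\sigma$ there is a list
of $C(\eta')R^3$ functions which approximate every possible $\Theta_t$ uniformly to
within $\eta'$. Indeed, it suffices to know $t$ and $\gamma(t)$ to within $\eta'/C$,
to know $a_t$ to within $\eta'/(CR)$, and to know $\bar\gamma(t)$. The latter is a
vertex of $\bar\sigma$, and $\gamma(t)$ is within distance $1$ of such a vertex.

Take $l$ independent copies of $\Theta_t$, replace each by its approximation from
the list, and let $\Phi'$ be $\Phi_{\bar\gamma}$ plus their average. At every point
$|\Phi'-\Phi_\gamma|\le C$ and $\IE(\Phi'-\Phi_\gamma)^2\le C(1/l+\eta'^2)$. Define
$p'_y$ and $\psi'$ from $\Phi'$ as in \eqref{psi}. The vector $\sqrt{p'_y}$ is the
normalization of $\sqrt{p_y}\,e^{(\Phi_\gamma-\Phi')/2}$. Therefore
\[
\|\psi'-\psi\|^2\le\int w(y)\big\|\sqrt{p'_y}-\sqrt{p_y}\big\|^2dy
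\le C\iint w(y)\,p_y(v)\,(\Phi'-\Phi_\gamma)^2\,dv\,dy .
\]
For some outcome this is at most $C(1/l+\eta'^2)$, which is less than $\eta^2$ for
suitable $l$ and $\eta'$. The number of possible $\psi'$ is at most
$e^{CR}(C(\eta')R^3)^l$. This is at most $e^{(C+1)R}$ for large $R$.
\end{proof}

\section{A Squeezing Theorem}\label{squeeze}

\begin{theorem}[Squeezing]\label{squeezing}
For every $\e>0$ there are a number $M_0\ge1$ and a locally finite partition of unity
$W_\zeta(\sigma,\tau)$, indexed by unit vectors $\zeta\in H$, with the following
properties. The $W_\zeta$ depend only on $\gamma_{\sigma,\tau}$, and they are
continuous together with their $\tau$-derivatives. For every $1$-Lipschitz map $f$
from $H$ to a Banach space, the function $\tilde f=\sum_\zeta W_\zeta f(\zeta)$
satisfies
\begin{enumerate}
\item $\|\tilde f-f\circ\psi\|\le\e$,
\item $|d\tilde f|_\sigma\le\e\,(M_0+M(\sigma))$,
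\item if $\sigma'$ is a neighbor of $\sigma$, then passing from $\sigma$ to $\sigma'$
changes $\tilde f$ and $d\tilde f$ by at most $M_0\,e^{M(\sigma)}\dist(\sigma,\sigma')$
in the norm $|\cdot|_\sigma$.
\end{enumerate}
\end{theorem}

Smoothing at a single scale would give (ii) with a fixed constant in place of $\e$.
The gain comes from averaging over many scales in the following lemma.

\begin{lemma}\label{gauss}
Let $k\ge1$ be an integer and $\eta=2^{-k}$. Let $P\subset H$ be a finite nonempty set
of unit vectors, and let $N\ge\max\{1,\log|P|\}$. There are smooth functions
$w_\zeta\ge0$ on $H$, for $\zeta\in P$, with sum $\chi\le1$, such that at every $\xi$
in the unit ball:
\begin{enumerate}
\item $\chi(\xi)=1$ if $\dist(\xi,P)\le\eta/2$.
\item $\sum w_\zeta(\xi)\|\zeta-\xi\|\le\chi(\xi)\sqrt{8/k}$.
\item For every linear map $A$ from a Euclidean space to $H$,
\[
\sum\|A^*\nabla w_\zeta(\xi)\|\,\|\zeta-\xi\|\le\big(2\sqrt{8N/k}+C_k\big)\,|A|_{HS}.
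\]
\item $\|\nabla\chi\|\le C_k$ and
$\sum(\|\nabla w_\zeta\|+\|\nabla^2w_\zeta\|)\le C_kN^2$.
\end{enumerate}
Here $C_k$ depends only on $k$.
\end{lemma}

\begin{proof}
For $b>0$ put $Z_b(\xi)=\sum_\zeta e^{-b\|\zeta-\xi\|^2}$ and
$\nu^b_\zeta(\xi)=e^{-b\|\zeta-\xi\|^2}/Z_b(\xi)$. The weights $\nu^b_\zeta$ are
proportional to $e^{2b\langle\xi,\zeta\rangle}$. So they depend only on the
projection of $\xi$ to the span of $P$, and the sums of the norms of their first and
second derivatives are $O(b)$ and $O(b^2)$. Let $Y$ be a standard Gaussian vector in
the span of $P$. Fix $\xi$, write $\nu_\zeta=\nu^b_\zeta(\xi+Y/(2\sqrt b))$, and put
\[
w^b_\zeta(\xi)=\IE\,\nu_\zeta,\qquad e_b=\IE\sum\nu_\zeta\|\zeta-\xi\|^2 .
\]
With $z=\zeta-\xi$, the weight $\nu_\zeta$ is proportional to
$e^{-b\|z\|^2+\sqrt b\langle Y,z\rangle}$. By Jensen's inequality
\[
\frac b4\sum\nu_\zeta\|z\|^2\le
\log\sum e^{-\frac34b\|z\|^2+\sqrt b\langle Y,z\rangle}
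-\log\sum e^{-b\|z\|^2+\sqrt b\langle Y,z\rangle}.
\]
The expectation of the first logarithm is at most $\log Z_{b/4}(\xi)$, because
$\log$ is concave and $\IE\,e^{\sqrt b\langle Y,z\rangle}=e^{b\|z\|^2/2}$. The second
logarithm is convex in $Y$, so its expectation is at least $\log Z_b(\xi)$. Thus
\[
b\,e_b\le4\log Z_{b/4}(\xi)-4\log Z_b(\xi).
\]
Take $b_j=4^jN$ and sum over $j=1,\dots,k$. If $\dist(\xi,P)\le\eta$ we obtain
\begin{equation}\label{telescope}
\sum_{j=1}^kb_j\,e_{b_j}\le4\log|P|+4b_k\eta^2\le8N .
\end{equation}
Gaussian integration by parts gives $\nabla w^b_\zeta=2\sqrt b\,\IE(\nu_\zeta Y)$.
Since $\IE\|A^*Y\|^2\le|A|_{HS}^2$, Cauchy--Schwarz yields
\[
\sum w^b_\zeta\,\|\zeta-\xi\|\le\sqrt{e_b},\qquad
\sum\|A^*\nabla w^b_\zeta\|\,\|\zeta-\xi\|\le2\sqrt{b\,e_b}\;|A|_{HS}.
\]
For the average $w^\circ_\zeta=\frac1k\sum_{j=1}^kw^{b_j}_\zeta$ these bounds become
$\sqrt{8/k}$ and $2\sqrt{8N/k}\,|A|_{HS}$, by \eqref{telescope}, provided
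$\dist(\xi,P)\le\eta$.

It remains to cut off. With $b=4N/\eta^2$ the function $\rho=-b^{-1}\log(Z_b/|P|)$
lies between $\dist(\xi,P)^2$ and $\dist(\xi,P)^2+\eta^2/4$. On the unit ball
$\|\nabla\rho\|\le4$ and $\nabla^2\rho=O(b)$. Let $\chi$ be a smooth function of $\rho$
with values in $[0,1]$, equal to $1$ for $\rho\le\eta^2/2$ and to $0$ for
$\rho\ge\eta^2$. Then $w_\zeta=\chi w^\circ_\zeta$ has the required properties.
\end{proof}

\begin{proof}[Proof of \ref{squeezing}]
Let $k$ be large and $\eta=2^{-k}$. Let $j_0\ge1$ be so large that Lemma~\ref{count}
applies with $\eta/3$ and $R=2^j$ for all $j\ge j_0$. By compactness, the set $P$
which it provides over $u$ works with $\eta/2$ over a neighborhood of $u$. Apply
Lemma~\ref{gauss} to these sets with $N=C_12^j$, and average the results by a finite
partition of unity on $X_0$. We get functions $w_{j,\zeta}$ and
$\chi_j=\sum_\zeta w_{j,\zeta}$ on $X_0\times H$. They still satisfy
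\ref{gauss}(ii)--(iv), and $\chi_j=1$ at $\psi(\sigma,\tau)$ whenever
$M(\sigma)\le2^j$. Evaluate everything at $\psi$ and put
\[
W_\zeta=\sum_{j\ge j_0}w_{j,\zeta}\prod_{j_0\le i<j}(1-\chi_i).
\]
Given $\sigma$, let $J\ge j_0$ be minimal with $2^J\ge M$. On $\sigma$ only the terms
with $j\le J$ occur, and $\sum W_\zeta=1$. By \ref{gauss}(ii) we have
$\|\tilde f-f\circ\psi\|\le\sqrt{8/k}$.

Since $d\tilde f=\sum dW_\zeta\otimes(f(\zeta)-f(\psi))$, Lemmas~\ref{HS} and
\ref{gauss} give
\[
|d\tilde f|_\sigma\le\sum|dW_\zeta|_\sigma\|\zeta-\psi\|
\le\big(Ck^{-1/2}2^{J/2}+C_kJ^2\big)\sqrt M ,
\]
where $C$ is independent of $k$. For $M\ge2^{j_0}$ we have $2^J\le2M$. So the right
hand side is at most $Ck^{-1/2}M+o(M)$ as $M\to\infty$. Choosing first $k$ and then
$M_0$ large gives (i) and (ii).

For (iii) we may assume $f(0)=0$. On $\sigma$ and its neighbors only the terms with
$j\le J+2$ occur. So there $\tilde f$ is the composition of $\psi$ with one map on the
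unit ball. By \ref{gauss}(iv) the first two derivatives of this map are bounded by a
polynomial in $M$. Lemma~\ref{HS} now gives (iii), after enlarging $M_0$.
\end{proof}

\section{The transfer complex}\label{complex}

\subsection{Chains and their norms}

Let $A$ be a $G$-algebra whose restriction to $X_0$ is unital. A \emph{chain} over
$u\in X_0$ of type $(n,a)$ is a compactly supported function $\xi$ which assigns to
each $n$-simplex $\sigma$ over $u$ a smooth $A_u$-valued $a$-form on $\Delta^n$. We
require $\xi(\sigma,\tau)$ and all its $\tau$-derivatives to be continuous. The
degree of $\xi$ is $n-a$. Let $C_u$ be the direct sum over all types. It is a right
$A_u$-module. A \emph{continuous family} of chains is defined by the same conditions
with additional parameters. An \emph{operator} is a family of module endomorphisms of
the $C_u$ which preserves continuous families.

A form $\alpha$ on a simplex defines the current $\omega\mapsto\int\omega\wedge\alpha$.
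By Stokes' theorem its boundary is a signed sum of $d\alpha$ and the restrictions of
$\alpha$ to the faces. We use this formula to define the differential
\[
\dd=\pm d+b
\]
on $C_u$. In the face term $b$ the omitted vertex is integrated out against
$\lambda^u$. If $f(\sigma,\tau)$ depends only on $\gamma_{\sigma,\tau}$, then
\begin{equation}\label{leibniz}
\dd(f\xi)-f\dd\xi=\pm df\wedge\xi .
\end{equation}
Integrating the forms of top degree over $\tau$ and $\sigma$ gives an equivariant
chain map $\aug\colon C_u\to A_u$. It is split by $i(x)=c\,x$, a chain of type $(0,0)$.

The norm depends on a number $M_0\ge1$ and on a non-increasing function
$L\colon[0,1]\to[1,\infty)$. For $\alpha\in\Lambda^a\otimes A_u$ put
\[
\|\alpha\|_{\sigma,\tau}=\exp\Big(5\sum_{i=0}^nm_i(2-\tau_i)\Big)\,
(M_0+M)^{-a}\,|\alpha|_\sigma .
\]
For a neighbor $\sigma'$ of $\sigma$ the three factors increase by at most
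$e^{20(n+1)}$, $3^a$ and $3^a$. Hence
\begin{equation}\label{neighbor}
\|\alpha\|_{\sigma',\tau}\le e^{23M(\sigma)}\|\alpha\|_{\sigma,\tau}.
\end{equation}
Also put $D_\tau(\sigma,\sigma')=\sum_{i=0}^nL(\tau_i)\,d(g_i,g_i')$.

\begin{definition}[Test fields]
A \emph{test field} at $\tau\in\Delta^n$ assigns to each $n$-simplex $\sigma$ over $u$
a linear functional $\omega(\sigma)$ on $\Lambda^a\otimes A_u$, such that for all
$\sigma$ and all neighbors $\sigma'$
\begin{align}
|\omega(\sigma)\alpha|&\le\|\alpha\|_{\sigma,\tau},\label{T1}\\
|\omega(\sigma)\alpha-\omega(\sigma')\alpha|
&\le D_\tau(\sigma,\sigma')\,e^{24M(\sigma)}\|\alpha\|_{\sigma,\tau}.\label{T2}
\end{align}
For a chain of type $(n,a)$ let $|\xi|$ be the supremum of
$|\int\omega(\sigma)\xi(\sigma,\tau)\,d\sigma|$ over all $\tau$ and all test fields
at $\tau$. For a general chain take the sum over the types.
\end{definition}

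Norms of operators are taken uniformly in $u$. We estimate them by applying the
transposed operators to test fields.

\begin{lemma}\label{basic}
\mbox{}
\begin{enumerate}
\item Each $g\in T$ defines a chain map $C_{s(g)}\to C_{r(g)}$ of norm at most $e^{35}$.
\item Let $f(\sigma,\tau)$ be an $A$-valued form of degree $j\in\{0,1\}$. Suppose
$|f|_\sigma\le c_1(M_0+M)^j$, and
$|f(\sigma,\tau)-f(\sigma',\tau)|_\sigma\le c_2e^{M}\dist(\sigma,\sigma')$ for
neighbors. Then $\xi\mapsto f\wedge\xi$ has norm at most $c_1+c_2/L(1)$.
\item The maps $\aug$ and $i$ are bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Translation by $g$ changes $m_0$ by at most $1$. It preserves the other $m_i$, and
hence $|\cdot|_\sigma$, as well as $D_\tau$. So $\|\cdot\|_{\sigma,\tau}$ changes by a
factor of at most $e^{10}\cdot e$, using $a\le M$, and $e^{24M}$ by at most $e^{24}$.

(ii) The transposed field is $\alpha\mapsto\omega(\sigma)(f\wedge\alpha)$. It satisfies
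\eqref{T1} up to the factor $c_1$. Write $f'=f(\sigma',\tau)$. For \eqref{T2} split the
difference as
\[
(\omega(\sigma)-\omega(\sigma'))(f\wedge\alpha)+\omega(\sigma')((f-f')\wedge\alpha),
\]
and use \eqref{neighbor} and $D_\tau\ge L(1)\dist$ on the second term.

(iii) The coefficient of an $n$-form $\alpha$ has norm at most
$m_1\cdots m_n|\alpha|_\sigma\le e^M|\alpha|_\sigma$. The volume of $\Delta^n$ is $1/n!$,
and $(M_0+M)^n/n!\le e^{M_0+M}$. Using constant test fields we get
$|\aug|\le e^{M_0}$. The map $i$ is bounded because $c$ has compact support.
\end{proof}

\subsection{The flow}

Let $g$ be an additional vertex. Shift a step function to the right by $t$, fill the
gap with $g$, and discard what lies beyond $1$. In coordinates this is the piecewise
affine map
\[
[0,1]\times\Delta^n\to\Delta^{n+1},\qquad
(t,\tau)\mapsto\big(t,\min\{\tau_1+t,1\},\dots,\min\{\tau_n+t,1\}\big),
\]
where the target is the simplex $(g,g_0,\dots,g_n)$. It is compatible with faces, and it
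is a homotopy from the inclusion of $\sigma$ to the constant map with value $g$.

The region where exactly the last $j$ jumps have been discarded is mapped onto the face
$\sigma_j=(g,g_0,\dots,g_{n-j})$. The fibers of this map are parametrized by
\[
\tau_{n-j+l}=1-t+ty_l,\qquad y\in\Delta^j .
\]
So the pushforward of the current of $\alpha$, pulled back to $[0,1]\times\Delta^n$, is a
sum of smooth forms on the faces $\sigma_j$. Up to sign they are
\begin{equation}\label{hj}
\int_{\Delta^j}t^j\,\pi^*\big(\iota_{\dd_{n-j+1}}\cdots\iota_{\dd_n}\alpha\big)\,dy .
\end{equation}
Here $\pi^*$ sends $d\tau_i$ to $d\tau_i'-dt$, where $(t,\tau'_1,\dots,\tau'_{n-j})$ are
the coordinates on $\sigma_j$.

Let $\theta\colon[0,1]\to[0,1]$ be smooth with $\theta(0)=1$. Define an operator
$h_\theta$ of degree $1$ as follows. Take the negative of this pushforward, multiply it
by $\theta(t)c(g)$, and integrate out the discarded vertices. Currents of smooth forms on
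distinct faces of a simplex are linearly independent. So the homotopy formula for
currents holds face by face, and it gives
\begin{equation}\label{homotopy}
\delta h_\theta=1-\theta(1)\,i\circ\aug-\Xi_\theta .
\end{equation}
Here $\Xi_\theta$ is defined like $h_\theta$, but with $\pm\theta'(t)\,dt\wedge$ in place
of $\theta(t)$. We write $h_1$ for the operator belonging to $\theta=1$.

\begin{lemma}\label{flow}
Transpose the $j$-th summand of $h_1$ at a point of the target with first coordinate $t$.
This turns a test field into an average over $y$ of fields which satisfy \eqref{T1} and
\eqref{T2} with the right hand sides multiplied by
\[
C\,e^{tM_0-j-tM(\sigma)} .
\]
The constant $C$ is universal.
\end{lemma}

\begin{proof}
Let $m=m_{n-j+1}+\dots+m_n\ge j$ be the discarded mass. Since $|g|\le1$, the mass $M'$ of
$\sigma_j$ satisfies $M-m\le M'\le M-m+3$. We estimate the three factors in
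$\|\cdot\|_{\sigma,\tau}$.

The contraction $\iota_{\dd_i}$ has norm at most $m_i$. If a covector $\xi$ involves only
$d\tau_1,\dots,d\tau_{n-j}$, then $\pi^*\xi$ has the coefficients
$(-\sum\xi_i,\xi_1,\dots,\xi_{n-j})$. Their sum is zero, so
$|\pi^*\xi|_{\sigma_j}\le|\xi|_\sigma$. Thus \eqref{hj} increases $|\cdot|_\sigma$ by at
most the factor $e^m\,t^j/j!$.

Since $a-j\le n-j\le M-m$, the factor depending on the degree contributes
\[
\frac{(M_0+M)^a}{(M_0+M')^{a-j}}\le(M_0+M)^j\Big(1+\frac m{M-m}\Big)^{a-j}
\le(M_0+M)^je^m .
\]
The exponent of the weight increases by at most $30-5m-5t(M-m)$. Finally
$t^j(M_0+M)^j/j!\le e^{tM_0+t(M-m)+m}$. The product of all this is at most
\[
e^{30+tM_0-2m-4t(M-m)}\le e^{30+tM_0-j-tM}.
\]
This proves the claim for \eqref{T1}. For \eqref{T2} note in addition that
$e^{24M'}\le e^{72}e^{24M}$, and that $D_\tau$ does not increase under the flow because
$L$ is non-increasing.
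\end{proof}

In particular $h_1$ is bounded, $\aug\circ h_1=0$ and $\delta h_1=1-i\circ\aug$. The
bound for $h_1$ depends on $M_0$, however. We now remove this dependence at the price of
an operator of finite rank.

\subsection{A parametrix of universally bounded norm}

An operator has \emph{finite rank} if it is a finite sum of terms
$\xi\mapsto e\cdot f(\xi)$. Here $e$ is a continuous family of scalar chains over $X_0$,
and $f$ is a bounded family of module maps $C_u\to A_u$ preserving continuity.

\begin{proposition}\label{parametrix}
There is a universal constant $D_0$ with the following property. Given $M_0\ge1$,
$L_0\ge1$ and $\e>0$, we can choose $L\ge L_0$, an odd operator $h$ and an even operator
$k$ of finite rank, with $\delta k$ bounded, such that
\[
|h|\le D_0,\qquad|\delta h-1+k|\le\e .
\]
\end{proposition}

\begin{proof}
Put $t_0=1/(2M_0)$. Choose $\theta$ equal to $1$ on $[0,t_0]$ and to $0$ on $[2t_0,1]$.
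By Lemma~\ref{flow} the norm of $h_\theta$ is universally bounded. By \eqref{homotopy} we
have $\delta h_\theta=1-\Xi$, where $\Xi=\Xi_\theta$ is a chain map involving only the
flow times $t_0\le t\le2t_0$.

{\bf Step 1. Discarding large mass.}
By Lemma~\ref{flow} the transpose of $\Xi$ multiplies the bounds \eqref{T1} and
\eqref{T2} by at most $Ce^{-t_0M(\sigma)}$, after summation over $j$. Choose an integer
$R$ with $Ce^{-t_0R}\le\e/8$. Let $\chi_0\colon V\to[0,1]$ be a compactly supported
Lipschitz function which is $1$ where $|g|\le R$. Put $\chi(\sigma)=\prod\chi_0(g_i)$ if
$n\le R$, and $\chi(\sigma)=0$ otherwise. Then $1-\chi$ vanishes unless $M>R$. Enlarge
$L_0$ so that it is much larger than the Lipschitz constant of $\chi$. The argument of
Lemma~\ref{basic}(ii) gives
\[
|\Xi(1-\chi)|\le\e/4\qquad\text{for every }L\ge L_0 .
\]

{\bf Step 2. Finite rank in the vertices.}
Let $Z'\subset V$ be a compact neighborhood of $Z=\supp\chi_0\cup\supp c$. In dimensions
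$n\le R+2$ call a field $\omega$ \emph{flat} if, in the standard norms,
$\|\omega(\sigma)\|\le1$ and $\|\omega(\sigma)-\omega(\sigma')\|\le D_\tau(\sigma,\sigma')$
for all $\sigma,\sigma'$. Flat fields define a seminorm $|\cdot|^\flat$. We have
$|\xi|^\flat\le C|\xi|$, because the weights grow exponentially in $M$. Conversely
$|\xi|\le C|\xi|^\flat$ if $\xi$ is supported on vertices in $Z'$, because a test field
times a Lipschitz cutoff is a bounded multiple of a flat field. In this step all
constants $C$ are independent of $L$ and of the number $\e'$ below.

Let $0<\e'<1$ and $\Lambda\ge1$. Cover $Z$ by finitely many open subsets of $Z'$ which
meet the fibers in sets of diameter at most $\e'/\Lambda$. Choose Lipschitz functions
$\chi_l\ge0$, compactly supported in these sets, with $\sum\chi_l\le1$ and equality on $Z$.
Choose $e_l\ge0$ in $C_c(V)$, supported in the same set as $\chi_l$, with integral $1$ on
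every fiber which meets $\supp\chi_l$. Consider the operator
$P\xi=\sum_le_l\int\chi_l\xi$ in one vertex variable. Its transpose $P^t$ does not increase
supremum norms. On $Z$ it moves a $\Lambda$-Lipschitz function by at most $\e'$. It turns
functions bounded by $1$ into $\Lambda'$-Lipschitz functions, for some $\Lambda'$ depending
on $P$.

We construct $L$ by descending induction. Put $t^j=jt_0/4$. The function $L$ will have a
constant value $L^j$ on $[t^j,t^{j+1})$, and we start with $L^j=L_0$ for $t^j\ge1$. Once
$L^{j-1}$ is known, choose $P_j$ as above for $\Lambda=L^{j-1}$, with constant
$\Lambda'_j$, and put
\[
L^{j-2}=(L^{j-1}+\Lambda'_j)/\e' .
\]
Let $P(t)=\sum_j\beta_j(t)P_j$, where $\beta_j$ is a smooth partition of unity on $[0,1]$
with $\supp\beta_j\subset(t^{j-1},t^{j+1})$. For $t\ge t_0$ and an $L(t)$-Lipschitz
function $\omega$ bounded by $1$ we now have two estimates. First, $\omega-P(t)^t\omega$ is
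at most $\e'$ on $Z$. Second, $L(t)$ plus the Lipschitz bound for $P(t)^t$ is at most
$\e'L(t-t_0)$.

On chains of dimension at most $R+1$ let $\mathbf P$ act by $P(\tau_i)$ in the $i$-th
vertex, for every $i\ge1$. Let $\omega$ be a flat field at a point $\tau$ with
$\tau_1\ge t_0$. Then $\omega-\mathbf P^t\omega$ is at most $(R+1)\e'$ on vertices in $Z$,
and it is $\e'L(\tau_i-t_0)$-Lipschitz in the $i$-th vertex for $i\ge1$. Now transpose
$\Xi\chi$. The vertex with index $0$ is integrated against $c$. The $i$-th vertex had
position at most $\tau_i-t_0$ before the flow, and $\chi$ confines it to $Z$. So we obtain
averages of flat fields multiplied by $C\e'$. For small $\e'$ the operator
$\mathbf T=\mathbf P\,\Xi\chi$ therefore satisfies
\[
|\Xi-\mathbf T|\le\e/2 .
\]

{\bf Step 3. Finite rank in $\tau$.}
Now $L$ is fixed, so the flat seminorms at different points $\tau$ are equivalent. The
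face operator $b$ is bounded for them. We have
$\delta\mathbf T=[\dd,\mathbf P]\,\Xi\chi+\mathbf P\,\Xi[\dd,\chi]$. These commutators
involve only face operators and derivatives of the $\beta_j$. So $\mathbf T$ and
$\delta\mathbf T$ are bounded, with values in chains of dimension at most $R+1$ supported
on $Z'$.

For forms on $\Delta^n$ let $k_1$ be the pullback by $\tau\mapsto(1-\eta)\tau+\eta y$,
averaged over $y$ against a smooth density supported in the interior. This is an integral
operator with smooth kernel. The straight line homotopy gives an operator $\mathbf s$, of
norm $O(\eta)$ in the supremum norm, with $[\pm d,\mathbf s]=1-k_1$. Hence
\[
\delta(\mathbf s\mathbf T)=\mathbf T-k_1\mathbf T+[b,\mathbf s]\mathbf T
-\mathbf s\,\delta\mathbf T=\mathbf T-k_1\mathbf T+O(\eta).
\]
Choose $\eta$ so small that the error is at most $\e/4$ and $|\mathbf s\mathbf T|\le1$.
Then approximate the kernel of $k_1$ by a polynomial kernel to get $k_0$ with
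$|(k_1-k_0)\mathbf T|\le\e/4$.

Put $h=h_\theta+\mathbf s\mathbf T$ and $k=k_0\mathbf T$. The values of $\mathbf T$ are
combinations of finitely many products of the densities $c$ and $e_l$, so $k$ has finite
rank. By Stokes' theorem $[d,k_0]$ is bounded in the supremum norm, so $\delta k$ is
bounded. Adding up the errors gives $|\delta h-1+k|\le\e$.
\end{proof}

\section{The transfer}\label{transfer}

\begin{theorem}[Vanishing]\label{vanishing}
Let $B$ and $Q$ be $G$-algebras. Let $\varphi_v\colon B\to Q$, $v\in H$, be
$C_0(X)$-linear $*$-homomorphisms such that:
\begin{enumerate}
\item $g\circ\varphi_v=\varphi_{o(g)v}\circ g$ on $B_{s(g)}$ for all $g\in G$.
\item The map $v\mapsto\varphi_v(b)$ is Lipschitz for all $b$ in a dense subspace of $B$.
\item $\varphi_v$ vanishes on $B_u$ for every unit vector $v\in L^2(G^u)$.
\end{enumerate}
Then $\varphi_0$ induces the zero map $F_0(B)\to F_0(Q)$.
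\end{theorem}

\begin{proof}
Write a class in $F_0(B)$ as $[\widehat{e+x}]-[e]$. Here $e\in M_N(\IC)$ is a projection,
$x\in\cala(G,M_N(B))$, and $y=(e+x)^2-(e+x)$ has norm less than $\exp(-35)/16$. By density
we may assume
\[
x(g)=\sum_la_l(g)\,b_l(r(g)),
\]
a finite sum with $a_l\in C_c(G)$ and with matrices $b_l$ over the subspace in (ii). Let
$T_1$ be the union of the supports of the $a_l$, and put $T=T_1\cup T_1T_1$. Choose a
compact $X_0$ whose interior contains $r(T)\cup s(T)$, and let $G_1$ be the restriction of
$G$ to this interior. We use the previous sections with these data and with
$A=M_N(Q^+)$, where $Q^+$ is the fiberwise unitization.

{\bf Step 1. The module.}
Let $R=\cala(G_1,A)\oplus A|_{X_0}$. The second summand is regarded as consisting of
sections concentrated on the units, so $R$ is a unital Banach algebra under convolution.
The $K$-theory of its ideal $\cala(G_1,M_N(Q))$ injects into $K_*(R)$, since $R$ arises from
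this ideal by two split extensions. So with $\bar q=e+\varphi_0(x)$ it suffices to show
\[
[\hat{\bar q}]=[e]\in K_0(R).
\]

Let $E_0$ consist of pairs of a continuous compactly supported family $\xi(g)\in C_{r(g)}$,
$g\in G_1$, and a continuous family $\xi'(u)\in C_u$, $u\in X_0$. Its seminorm $|\cdot|$ is
the sum of \eqref{norm} for $\xi$ and the supremum for $\xi'$. Convolution makes the
Hausdorff completion $E$ of $E_0$ for $|\cdot|+|\dd\,\cdot|$ a Banach right $R$-module as in
Subsection~\ref{index}. Operators on chains act pointwise on $E_0$. Because $\cala(G)$ is
unconditional, they do so with the same bounds. Operators of finite rank give maps of finite
rank. In particular we have $\aug$, $i$ and $h_1$ as in Proposition~\ref{indexprop}(ii).

Let $z(g;\sigma,\tau)\in A_{r(g)}$ be continuous together with its $\tau$-derivatives,
supported in $g\in T$, and dependent only on $g$ and $\gamma_{\sigma,\tau}$. Such a
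\emph{kernel} acts on $E_0$ by sending $(\xi,\xi')$ to the pair with second entry zero and
first entry
\[
g\mapsto\int z(g')\cdot g'\big(\xi(g'^{-1}g)\big)\,d\lambda^{r(g)}(g')
+z(g)\cdot g\big(\xi'(s(g))\big).
\]
Composition corresponds to convolution of kernels. Suppose $f\in C_c(G)$ dominates the norm
of multiplication by $z(g)$ on $C_{r(g)}$. Then Lemma~\ref{basic}(i) and unconditionality give
\begin{equation}\label{kernel}
|z|\le\exp(35)\,\|f\|_\cala .
\end{equation}
By \eqref{leibniz} the same estimate holds for $\delta z$, with $dz(g)\wedge$ in place of $z(g)$.

{\bf Step 2. Applying the Squeezing Theorem.}
Put $D=\max\{D_0,\,2+\exp(35)\|x\|\}$. Let $0<\e<1$, and take $M_0$ and $W_\zeta$ from
Theorem~\ref{squeezing}. By Proposition~\ref{parametrix} choose $L\ge M_0/\e$ together with
$h$ and $k$ such that $|h|\le D$ and $|\delta h-1+k|\le\e_D$. For $t\in[0,1]$ consider the kernel
\[
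z_t(g;\sigma,\tau)=\sum_\zeta W_\zeta(\sigma,\tau)\,\varphi_{t\zeta}(x(g)).
\]
From now on constants depend only on $x$ and the family $\varphi_v$. By
Theorem~\ref{squeezing}, $z_t$ is within $C\e$ of $\varphi_{t\psi}(x)$ and satisfies
$|dz_t|_\sigma\le C\e(M_0+M)$. Moreover Lemma~\ref{basic}(ii) applies with $c_2=CM_0$ to $z_t$,
to $dz_t$ and to the convolution square of $z_t$.

Since $\psi$ is equivariant, (i) shows that $x\mapsto\varphi_{t\psi}(x)$ respects
convolution. It is also pointwise contractive. So for $q_t=e+z_t$ the kernel of $q_t^2-q_t$ is
within $C\e$ of $\varphi_{t\psi}(y)$. Now \eqref{kernel} gives
\begin{equation}\label{estimates}
|q_t|\le1+\exp(35)\|x\|+C\e,\qquad|q_t^2-q_t|\le\tfrac1{16}+C\e,\qquad|\delta q_t|\le C\e .
\end{equation}

{\bf Step 3. Comparing indices.}
If $|t-t'|\le\e$, then convex combinations of $z_t$ and $z_{t'}$ are still within $C\e$ of
$\varphi_{t\psi}(x)$. So \eqref{estimates} holds along the segment from $q_t$ to $q_{t'}$. By
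(iii) we have $\varphi_\psi(x)=0$. So \eqref{estimates} also holds along the segment from $q_1$
to $e$. For small $\e$ we obtain a piecewise linear path of admissible elements from $q_0$ to $e$.

The kernel $z_0=\varphi_0(x)$ does not depend on $(\sigma,\tau)$. Hence $\delta q_0=0$ and
$\aug\circ q_0=\bar q\cdot\aug$. Proposition~\ref{indexprop} yields
$[\hat{\bar q}]=\ind(q_0)=\ind(e)=[e]$.
\end{proof}

\section{The Bott map and its left inverse}\label{bott}

If $O(H)$ acts on a separable $C^*$-algebra $\fB$, continuously for the strong topology, then
$o$ makes $\fB_X=C_0(X,\fB)$ a $G$-algebra. Put $S=C_0(-1/4,1/4)\subset C_0(\IR)$.

\subsection{The algebras}

Let $\calf=\mathrm{Sym}(H_\IC)\otimes\Lambda(H_\IC)$ be the Fock space. It is graded by the
parity $\varepsilon$ of the exterior degree. Let $P_k$ be the projection onto total degree at
most $k$. Write $b(v)$ and $f(v)$ for the bosonic and fermionic annihilation operators, and
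$b_i$, $f_i$ for their values on an orthonormal basis of $H$. For a symmetric operator
$a=(a_{ij})$ on $H$ put $Q_a=\sum a_{ij}b_i^*f_j$. For diagonal $a,a'$ the anticommutators are
\[
\{Q_a,Q_{a'}\}=0,\qquad\{Q_a,Q_{a'}^*\}=\sum a_{ii}a'_{ii}\,(b_i^*b_i+f_i^*f_i).
\]
The operator $\mathbf B=Q_1+Q_1^*$ is odd, self-adjoint and $O(H)$-invariant, and $\mathbf B^2$ is
the total degree. Put $\mathbf c(v)=f(v)+f(v)^*$, so that $\mathbf c(v)^2=\|v\|^2$. For $x\in\IR$,
$t>0$ and $v\in H$ let
\[
C_v=x\varepsilon+t\mathbf B-\mathbf c(v).
\]
For $\varphi\in C_0(\IR)$ and fixed $t$ we regard $\varphi(C_v)$ as a function of $x$. Since
$C_0^2=x^2+t^2\mathbf B^2$, this function lies in $C_0(\IR,{\mathcal B}(\calf))$ and depends
continuously on $t$. It is Lipschitz in $v$, uniformly in $t$, if $\varphi$ is smooth and compactly
supported.

Let $\cald$ be the $C^*$-algebra generated by all these functions and their products with the
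$\mathbf c(w)$. Let $\tilde\fB\subset C_b((0,1],\cald)$ be generated by $C_0((0,1],\cald)$, the
functions
\[
\beta_v(\varphi)\colon t\mapsto\varphi(C_v),
\]
and their products with the $\mathbf c(w)$. Let $\pi\colon\tilde\fB\to\fB$ be the quotient by the
contractible ideal $C_0((0,1],\cald)$. These algebras are separable, $O(H)$ acts continuously on
them, and $g\beta_v=\beta_{gv}$ for $g\in O(H)$.

\begin{lemma}\label{central}
For even $\varphi$ the element $\pi\beta_v(\varphi)$ is central in $\fB$. If $\varphi,\varphi'$ are
supported in $(-1/2,1/2)$ and $\|v-w\|\ge1$, then $\pi(\beta_v(\varphi)\beta_w(\varphi'))=0$. The
map $\pi$ has a completely positive contractive section $\sigma_0$.
\end{lemma}

\begin{proof}
We have $\{C_v,\mathbf c(w)\}=t(b(w)+b(w)^*)-2\langle v,w\rangle$. Hence
\[
[C_v^2,\mathbf c(w)]=[C_v,\{C_v,\mathbf c(w)\}]=t^2(f(w)^*-f(w)),
\]
which has norm $t^2\|w\|$. As $C_w=C_v+\mathbf c(v-w)$, the commutators of $(1+C_v^2)^{-1}$ with
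$\mathbf c(w)$ and with the resolvents of $C_w$ tend to zero with $t$. This proves the first claim.

Consider a nonzero factor representation of $\fB$, extended to the multipliers $\mathbf c(w)$. In it
each $(1+C_v^2)^{-1}$ is a scalar. If one of these scalars were zero, then all would be by the
resolvent identity, and the representation would be zero. So the $C_v=C_0-\mathbf c(v)$ become
bounded operators with scalar squares. If $\|C_v\|<1/2$ and $\|C_w\|<1/2$, then $\|v-w\|<1$. This
proves the second claim. Finitely many $C_v$ generate a quotient of a finite dimensional Clifford
algebra, so the image of $\fB$ is an AF-algebra. Thus all factor representations of $\fB$ generate
injective von Neumann algebras, and $\fB$ is nuclear \cite{CE2}. The section exists by \cite{CE1}.
\end{proof}

\begin{proposition}\label{dirac}
The homomorphism $\beta_0\colon S_X\to\tilde\fB_X$ has a left inverse $\alpha$ in $KK_G$.
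\end{proposition}

\begin{proof}
Evaluate at $t=1$ and then let $t\to\infty$. This deforms $\beta_0$ equivariantly into
$\iota\colon S\to\cald$, where $\iota(\varphi)(x)=\varphi(x)P_0$. It suffices to find a left inverse
for $\iota$.

Choose diagonal finite rank operators $0\le u_n\le1$ on $H$ which fix the first $n$ basis vectors
and satisfy $\|[u_n,o(g)]\|\le2^{-n}$ on the $n$-th set of a compact exhaustion of $G$. They exist by
the usual convexity argument for quasicentral approximate units. The diagonal operator
$a=1+\sum(1-u_n)$ has compact inverse, and $o(g)\,a\,o(g)^{-1}-a$ is bounded and norm continuous in
$g$. Put
\[
\mathbf D=\varepsilon(Q_a-Q_a^*),\qquad U_x=(1+ix\mathbf D)(1+x^2\mathbf D^2)^{-1/2}\quad(x>0).
\]
The operator $\mathbf D$ is self-adjoint, and it has compact resolvent because
$\mathbf D^2=\{Q_a,Q_a^*\}$. It commutes with $\mathbf B$ and the $P_k$ and anticommutes with
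$\varepsilon$. The $U_x$ are unitary.

The operators $[\mathbf D,\mathbf c(v)]P_k$, for finitely supported $v$, and
$(g\mathbf Dg^{-1}-\mathbf D)P_k$ are bounded. The latter is norm continuous in $g$. By the standard
estimates for the bounded transform \cite{BJ}, the operators
\begin{equation}\label{compact}
[U_x,\mathbf c(v)]P_k\qquad\text{and}\qquad(gU_xg^{-1}-U_x)P_k
\end{equation}
are compact and norm continuous, and they tend to zero with $x$, locally uniformly in $g$. By
continuity this holds for all $v$. Note that $P_ky\to y$ in norm for every $y\in\cald$.

We claim that $x\mapsto U_xy(x)-y(-x)U_x$ lies in $C_0((0,\infty),{\mathcal K}(\calf))$ for all
$y\in\cald$. The set of such $y$ is a $C^*$-algebra, and by \eqref{compact} it is stable under
multiplication by the $\mathbf c(w)$. For $y=(C_v+i)^{-1}$ the expression equals
\[
y(-x)\Big([U_x,\mathbf c(v)]-2x\varepsilon(1+x^2\mathbf D^2)^{-1/2}\Big)y(x).
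\]
Since $\|y(\pm x)\|=O(1/x)$ at infinity, the claim follows.

So the two representations $y\mapsto y(x)$ and $y\mapsto y(-x)$ on $C_0(X\times(0,\infty),\calf)$,
together with $U$, form a Kasparov cycle for $(\cald_X,C_0(0,\infty)_X)$. It is equivariant by
\eqref{compact}. On the range of $P_0$ we have $U_x=1$. Up to a degenerate cycle, the composition
with $\iota$ is therefore given by the pair $\varphi\mapsto(\varphi(x),\varphi(-x))$. On
$C_0(0,1/4)\subset S$ this is the inclusion into $C_0(0,\infty)$. Hence the composition is a
$KK_G$-equivalence.
\end{proof}

\subsection{Proper ideals}

Consider the elements $u\mapsto a(u)\,\pi\beta_{v(u)}(\varphi)$ of $\fB_X$. Here $a\in C_c(X)$, $v$ is a
continuous unit section of the field $L^2(G^u)$ over $\supp a$, and $\varphi$ is even and supported in
$(-1/2,1/2)$. By Lemma~\ref{central} they generate a central invariant subalgebra
$C_0(Y)\subset\fB_X$. For two such sections, $\langle v(r(g)),o(g)w(s(g))\rangle$ tends to zero as
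$g\to\infty$. By Lemma~\ref{central} again, the product of one generator with the $g$-translate of
another vanishes for $g$ outside a compact set. So $Y$ is a proper $G$-space.

Let $J\subset\fB_X$ be the ideal generated by $C_0(Y)$. Call an ideal $I\subset J$ \emph{bounded} if it
is generated by $C_0(Y_0)$ for an open invariant $Y_0\subset Y$ with $G$-compact closure. Bounded
ideals are proper $G$-algebras, and their union is dense in $J$. We write $\tilde J$ and $\tilde I$ for
the preimages in $\tilde\fB_X$.

\begin{lemma}\label{lift}
For a bounded ideal $I$ the map $\pi\colon\tilde I\to I$ has a right inverse $\mathfrak s$ in $KK_G$. It
is the composition of the inverse of a $KK_G$-equivalence $I'\to I$, a homomorphism
$I'\to\tilde I\otimes_X\IK$, and the Morita equivalence for $\IK={\mathcal K}(L^2G)$.
\end{lemma}

\begin{proof}
Choose $c_1\ge0$ in $C_c(Y)$ such that $\int g(c_1)^2\,d\lambda(g)$ is at most $1$, and equal to $1$ on
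$Y_0$. Choose $c_2\in C_c(Y)$ with $0\le c_2\le1$ and $c_2c_1=c_1$. On the Hilbert module
$L^2G\otimes_X\fB_X$ the kernel $g(c_1)\,g'(c_1)$ defines an invariant positive contraction $p$. Over
$Y_0$ it is the projection onto the invariant unit vector $g\mapsto g(c_1)$. So $j(a)=ap$ is a
homomorphism $I\to I\otimes_X\IK$ which is inverse to the Morita equivalence.

The kernel of $p$ has the form $g(k(g^{-1}g'))$, where $k(g)=c_1\,g(c_1)$ has compact support because $Y$
is proper. Replacing $k$ by $\sigma_0\circ k$ gives a bounded invariant operator $p'$ on
$L^2G\otimes_X\tilde\fB_X$ which lifts $p$. Then $\tilde p=p'\max\{1,|p'|\}^{-1}$ is an invariant
contraction lifting $p$.

For $a\in I$ let $m(a)$ be multiplication by the function $g\mapsto g\,\sigma_0(c_2\,g^{-1}(a))$. The map
$m$ is equivariant, completely positive and contractive. For $a\in C_c(Y)I$ this function has compact
support, so $m(a)p'$ is compact. Hence $a\mapsto\tilde p^*m(a)\tilde p$ is an equivariant completely
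positive contraction $I\to\tilde I\otimes_X\IK$, and it lifts $j$. Let $I'$ be the pullback of
$\tilde I\otimes_X\IK\to I\otimes_X\IK$ along $j$. By \ref{formal}(iii) the map $I'\to I$ is a
$KK_G$-equivalence.
\end{proof}

\section{Surjectivity}\label{secsurj}

\begin{theorem}\label{surj}
The map $\mu\colon\Kt_*(G,B)\to F_*(B)$ is surjective for every $G$-algebra $B$.
\end{theorem}

\begin{proof}
By Bott periodicity it suffices to treat a class $x\in F_0(S\otimes B)$, for all $B$. Let $Q$ be the
quotient of $\tilde\fB_X\otimes_XB$ by $\tilde J\otimes_XB$, and let $\varphi_v\colon S\otimes B\to Q$ be
induced by $\beta_v$. The family $\varphi_v$ is equivariant, and it is Lipschitz on a dense subspace.
Choose an even function $\chi$ supported in $(-1/2,1/2)$ with $\chi=1$ on $[-1/4,1/4]$. For $f\in S$ we
have $\beta_v(f)=\beta_v(\chi)\beta_v(f)$. This lies in $\tilde J_u$ if $v$ is a unit vector in $L^2(G^u)$.
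So Theorem~\ref{vanishing} applies, and $(\beta_0)_*x$ maps to zero in $F_0(Q)$.

By \ref{formal}(ii), $(\beta_0)_*x$ comes from some $x'\in F_0(\tilde I\otimes_XB)$ for a bounded ideal $I$.
The kernel of $\pi$ is contractible, so $\pi_*$ is bijective on $F_0$, and hence
$x'=\mathfrak s_*\pi_*x'$. The algebra $I\otimes_XB$ is proper. So $\pi_*x'$ is in the image of $\mu$ by
\ref{formal}(iv). By naturality the same holds for $x'$, for $(\beta_0)_*x$, and for
$x=\alpha_*(\beta_0)_*x$.
\end{proof}

\section{Injectivity}\label{secinj}

\begin{theorem}\label{inj}
The map $\mu\colon\Kt_*(G,B)\to F_*(B)$ is injective for every $G$-algebra $B$.
\end{theorem}

We identify $\Kt_*(G,B)$ with $\Kt_{*+1}(G,S\otimes B)$. On the left hand side of the assembly map the
Bott map can be moved into a proper ideal directly.

\begin{lemma}\label{local}
For $y\in\Kt_*(G,B)$ there are a bounded ideal $I$ and a class $y'\in\Kt_{*+1}(G,I\otimes_XB)$ in the image
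of $\nu_Y$, such that $\mathfrak s_*y'$ maps to $(\beta_0)_*y$ in $\Kt_{*+1}(G,\tilde\fB_X\otimes_XB)$.
\end{lemma}

\begin{proof}
Let $y\in KK^*_G(C_0(Z),B)$ with $Z$ proper and $G$-compact, and let $c_Z$ be a cutoff function on $Z$. For
$z\in Z$ over $u$ put $v_z(g)=c_Z(g^{-1}z)^{1/2}$. This is a continuous equivariant family of unit vectors
$v_z\in L^2(G^u)$. With $\chi$ as in the last proof, let $\Omega\subset Z\times_XY$ be the set where the
function $\pi\beta_{v_z}(\chi)$ equals $1$. It is closed and invariant, and it is proper over $Z$. So it is
$G$-compact. Choose a bounded ideal $I$ such that $Y_0$ contains the image of $\Omega$.

The $\beta_{v_z}$ define a homomorphism $\tilde\Theta\colon C_0(Z)\otimes S\to C_0(Z)\otimes_X\tilde I$. Put
$\Theta=\pi\circ\tilde\Theta$ and $y'=\Theta^*(y\otimes1_I)$. The values of $\Theta$ are supported on
$\Omega$. So $\Theta$ factors over a $C_0(Y)$-linear homomorphism from $C_0(\Omega)\otimes S$. This shows that
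$y'$ is in the image of $\nu_Y$.

After tensoring with $C_0(Z)$ we can average $\sigma_0$ with $c_Z$ to an equivariant section of $\pi$. So
$\pi$ becomes a $KK_G$-equivalence, with inverse $\mathfrak s$. Therefore
$\mathfrak s_*y'=\tilde\Theta^*(y\otimes1_{\tilde I})$. In $\tilde\fB_X$ the homotopy $\beta_{tv_z}$,
$t\in[0,1]$, identifies this class with $(\beta_0)_*y$.
\end{proof}

\begin{lemma}\label{proper}
If $B$ is proper, then $\mu$ is bijective.
\end{lemma}

\begin{proof}
Let $B$ be proper over $Y'$. By \ref{formal}(iv) we have to show that $\nu_{Y'}$ is surjective. Given $y$,
take $I$ and $y'$ from Lemma~\ref{local}. The algebra $I\otimes_XB$ is proper over $Y$, over $Y'$ and over
$Y\times_XY'$. The forgetful map for the last space factors over the other two. By \ref{formal}(iv) all three
therefore have the same image. So $y'$ is in the image of $\nu_{Y'}$. Classes in $KK_G$ tensored with $1_B$
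are $C_0(Y')$-linear and hence preserve this image. Applying $\mathfrak s$, the inclusion of $\tilde I$, and
$\alpha$ shows that $y$ is in the image of $\nu_{Y'}$.
\end{proof}

\begin{proof}[Proof of \ref{inj}]
Suppose $\mu(y)=0$. Take $I$ from Lemma~\ref{local} and $I'$ from Lemma~\ref{lift}, and consider the
homomorphism
\[
f\colon I'\otimes_XB\to\tilde\fB_X\otimes_X\IK\otimes_XB .
\]
Up to the Morita equivalence we have $(\beta_0)_*y=f_*y'$ for some $y'\in\Kt_{*+1}(G,I'\otimes_XB)$. Then
$f_*\mu(y')=0$. So $\mu(y')$ comes from $F_{*+1}$ of the mapping cone $C_f$. By Theorem~\ref{surj} it comes
from $\mu(z)$ for some $z\in\Kt_{*+1}(G,C_f)$.

The algebra $I'\otimes_XB$ is $KK_G$-equivalent to a proper algebra. So its assembly map is injective by
Lemma~\ref{proper}, and $y'$ is the image of $z$. The composition of $C_f\to I'\otimes_XB$ with $f$ is null
homotopic. Hence $(\beta_0)_*y=f_*y'=0$, and $y=\alpha_*(\beta_0)_*y=0$.
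\end{proof}

\end{document}
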